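\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\Hom}{{\sf Hom}}
\newcommand{\RHom}{\mathbf{R}{\sf Hom}}
\newcommand{\End}{{\sf End}}
\newcommand{\Ext}{{\sf Ext}}
\newcommand{\CM}{{\sf CM}}
\newcommand{\fd}{{\sf fd}\,}
\newcommand{\Spec}{{\sf Spec}\,}
\newcommand{\Sing}{{\sf Sing}\,}
\newcommand{\supp}{{\sf supp}\,}
\newcommand{\RG}{\mathbf{R}\Gamma}
\newcommand{\ten}{\otimes}
\newcommand{\lten}{\overset{\mathbf{L}}{\otimes}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Aa}{\mathcal{A}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Dd}{\mathcal{D}}
\newcommand{\Ee}{\mathcal{E}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Ss}{\mathcal{S}}
\newcommand{\Tt}{\mathcal{T}}
\newcommand{\Ww}{\mathcal{W}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
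\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\begin{document}

\title[Calabi-Yau DG algebras and threefold singularities]{Calabi-Yau DG algebras and cluster categories of threefold singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A non-commutative crepant resolution of a threefold singularity is a noetherian $3$-Calabi-Yau algebra, and the singularity is a moduli space of its modules. We prove a converse in which the algebra need not be noetherian, graded, or concentrated in degree zero. Let $B$ be a non-positive bimodule $3$-Calabi-Yau DG algebra, for instance the Ginzburg algebra of any quiver with potential. Consider a three dimensional variety of semisimple modules with indivisible dimension vector, whose general member is simple and has no extensions with the other simple modules that occur. We show that its normalization is Gorenstein, and that each of its complete local rings has a non-commutative crepant resolution. At an isolated singular point the stable category of Cohen-Macaulay modules is therefore a generalized cluster category. The isolated singularities obtained in this way are exactly those having a cluster tilting module.
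\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Stable categories of Cohen-Macaulay modules over Gorenstein isolated singularities and generalized cluster categories \cite{Ami09} are two main sources of Calabi-Yau triangulated categories. Amiot, Iyama and Reiten \cite{AIR15} linked them through a bimodule Calabi-Yau algebra $B$, assumed to be noetherian and graded of Gorenstein parameter one, and they applied this to cyclic quotient singularities and consistent dimer models. For quivers with potential in dimension three, Thanhoffer de V\"olcsey and Van den Bergh \cite{TV16} obtained an equivalence without a grading. In their work, as in these applications, $B$ is a non-commutative crepant resolution (NCCR for short) in the sense of \cite{VdB04}.

The problem is thus to find an NCCR. A commutative crepant resolution does not suffice: the hypersurface $x_0^4+x_1^3+x_2^3+x_3^3=0$ has one, but Dao showed that it has no NCCR \cite{Dao10,VdB22}. On the other hand, Calabi-Yau \emph{DG algebras} are easy to construct, since every quiver with potential gives one \cite{Gin06,Kel11}. They usually have cohomology in negative degrees, and the Jacobian algebra is usually not noetherian. Many of them nevertheless have a threefold as a moduli space of modules. The best understood examples come from dimer models which are not consistent. Their moduli spaces were studied by Ishii and Ueda \cite{IU08} with toric methods, and related non-noetherian algebras by Beil \cite{Bei18}.

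One may ask whether these DG algebras reach singularities which NCCRs do not. We show that they do not, under a separation condition which every NCCR satisfies. Let $B$ be a non-positive bimodule $3$-Calabi-Yau DG algebra, and let $Z$ be a three dimensional closed subvariety of the space of semisimple $H^0(B)$-modules with a given indivisible dimension vector. Suppose that a general point of $Z$ is a simple module having no extensions with any other simple summand of a point of $Z$. Our main result, Theorem~\ref{main}, says that
\begin{center}
\emph{the normalization of $Z$ is Gorenstein, and each of its\\ complete local rings $\widehat R$ has an NCCR.}
\end{center}
When $\widehat R$ is an isolated singularity, this gives a quiver with potential $(Q,W)$ and a triangle equivalence
\[\underline{\CM}(\widehat R)\simeq\Cc_{(Q,W)}.\]
The separation condition holds as soon as $H^0(B)$ becomes a matrix algebra over a three dimensional domain after inverting a central element (Corollary~\ref{normal element}). So the existence of an NCCR can be deduced from a computation on an open set avoiding all the singular points. We also obtain a characterization of the isolated threefold singularities having a cluster tilting module (Corollary~\ref{characterization}).

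The construction of commutative resolutions in Section~2 follows the method of Bridgeland, King and Reid \cite{BKR01} and Van den Bergh \cite{VdB04}. In our situation it gives only a fully faithful functor, and the tautological bundle has no reason to be tilting. The difficulty is that a fixed simple module can occur in every point of a divisor of $Z$. For skew group algebras, rigid submodules and quotients along compact exceptional divisors play a central role in the work of Craw and Ishii \cite{CI04}, which was extended by Yamagishi \cite{Yam22}. We borrow from these papers the idea of dealing with such modules by changing the stability parameter. Our divisors are not compact, and we do not cross walls one at a time. Instead we define a single parameter from multiplicities along the divisors, and we show that its stable modules play the role of the simple modules over an NCCR.

The method is special to dimension three. In particular it does not settle the existence of NCCRs for toric singularities of higher dimension.

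\medskip
Section~1 collects the results we use. In Section~2 we construct crepant resolutions locally on $Z$. In Section~3 we attach to each finite dimensional module a complex on such a resolution and study its support. The main theorem is proved in Section~4. Section~5 contains applications, including one to arbitrary finite subgroups of ${\sf SL}_3(\CC)$, and Section~6 treats dimer models.

\subsection*{Notation}
We work over $\CC$, and $D$ is the $\CC$-dual. Modules are right modules, and $\fd J$ is the category of finite dimensional modules over an algebra $J$. For a DG algebra $B$ we write $B^{\rm e}=B^{\rm op}\ten B$, and $\Dd^{\sf fd}(B)\subset\Dd(B)$ consists of the objects with finite dimensional total cohomology. The dual of a perfect complex of sheaves is denoted by $(-)^\vee$. Points are closed points, and neighbourhoods are Euclidean unless stated otherwise. We use GAGA without comment for complexes supported on a projective fibre.

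\section{Background material}

\subsection{Calabi-Yau DG algebras}

\begin{dfn}\cite{Gin06}
A DG algebra $B$ is \emph{bimodule $3$-Calabi-Yau} if it is perfect over $B^{\rm e}$ and $\RHom_{B^{\rm e}}(B,B^{\rm e})[3]\simeq B$ in $\Dd(B^{\rm e})$.
\end{dfn}

The non-completed Ginzburg algebra of a finite quiver with potential is an example \cite{Kel11}. Its zeroth cohomology is the Jacobian algebra.

Let $B$ be bimodule $3$-Calabi-Yau and concentrated in non-positive degrees, and put $J=H^0(B)$. We view $J$-modules as DG $B$-modules, and \emph{we compute all $\Ext$ groups in $\Dd(B)$}. For $J$-modules they vanish in negative degrees, and in degrees $0$ and $1$ they are those of $J$. We have
\begin{equation}\label{CY}
\Ext^i(F,G)\simeq D\Ext^{3-i}(G,F)\quad\text{for }F,G\in\Dd^{\sf fd}(B).
\end{equation}
More generally, let $\mathcal F$ and $\mathcal G$ be families of $J$-modules, that is, vector bundles with an action of $J$, on the same space. Then
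$\RHom_B(\mathcal F,\mathcal G):=\RHom_{B^{\rm e}}(B,\mathcal F^\vee\ten\mathcal G)$
is a perfect complex of sheaves whose formation commutes with base change. It is isomorphic to $(\mathcal F^\vee\ten\mathcal G)\lten_{B^{\rm e}}B[-3]$, so
\begin{equation}\label{CY families}
\RHom_B(\mathcal F,\mathcal G)\simeq\RHom_B(\mathcal G,\mathcal F)^\vee[-3].
\end{equation}

\subsection{Non-commutative crepant resolutions}

An \emph{NCCR} of a normal Gorenstein domain $R$ is an algebra $\End_R(M)$, with $M\ne0$ reflexive, which has finite global dimension and is a maximal Cohen-Macaulay $R$-module.

\begin{thm}\label{known}
Let $R$ be a complete local normal Gorenstein $\CC$-algebra of dimension three with residue field $\CC$.
\begin{itemize}
\item[(a)] \cite{VdB04,IW14b} The endomorphism algebra of a tilting bundle on a projective crepant resolution of $\Spec R$ is an NCCR.
\item[(b)] \cite[Section 5]{IW14a} If $R$ has an NCCR, then it has one of the form $\End_R(R\oplus M)$. If $R$ is an isolated singularity, the modules $R\oplus M$ giving NCCRs are the $2$-cluster tilting objects of $\CM(R)$.
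\item[(c)] \cite[Prop.~1.2]{TV16} If $R$ is an isolated singularity with such an NCCR, then $\underline{\CM}(R)$ is triangle equivalent to the generalized cluster category of a Jacobi-finite quiver with potential.
\end{itemize}
\end{thm}

\subsection{Moduli spaces and perfect complexes}\label{moduli}

Let $J'$ be a finitely generated algebra with a complete set of orthogonal idempotents $\varepsilon_0,\dots,\varepsilon_k$. Let $\delta\in\ZZ_{\ge0}^{k+1}$ and $\theta\in\mathbb Q^{k+1}$ satisfy $\theta\cdot\delta=0$, and put $\theta(F)=\sum_j\theta_j\dim F\varepsilon_j$. A module $F$ is \emph{$\theta$-semistable} if $\theta(F)=0$ and $\theta(Q)\le0$ for all quotients $Q$ of $F$. The semistable modules form a length category closed under kernels, cokernels and extensions. Its simple objects are called \emph{$\theta$-stable}, and we call composition factors in this category \emph{$\theta$-factors}.

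By \cite{Kin94}, the semistable modules of dimension vector $\delta$ have a moduli space $M'_\theta$, projective over the affine scheme $M'_0$. Two modules give the same point if and only if they have the same $\theta$-factors with multiplicities. For a family $\Ee$, the class $\sum_j\theta_jc_1(\Ee\varepsilon_j)$ is the pull-back of an ample class on $M'_\theta$. We call $\theta$ \emph{generic} if $\theta\cdot\alpha\neq0$ for all dimension vectors $0<\alpha<\delta$. If $\delta$ is indivisible, then generic parameters are dense, and for them $M'_\theta$ is a fine moduli space of stable modules.

We also need two facts on perfect complexes.

\begin{thm}\label{perfect}
\begin{itemize}
\item[(a)] \cite[Section 5]{BKR01}, \cite{BI06} Let $A$ be a noetherian local $\CC$-algebra of dimension $d$, and let $P$ be a complex of finitely generated free $A$-modules in degrees $-d,\dots,0$. If $H^*(P)$ has finite length and $H^0(P)$ is the residue field, then $A$ is regular and $P\simeq H^0(P)$.
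\item[(b)] \cite[Thm 3.15]{Tho97} On a noetherian scheme, a thick tensor ideal of perfect complexes which contains $P$ contains every perfect complex supported in $\supp P$.
\end{itemize}
\end{thm}

\section{Crepant resolutions from Calabi-Yau DG algebras}

Let $B$ be a DG algebra and $J=H^0(B)$. In Sections 2, 3 and 4 we make the following assumption.

\smallskip
(A1) $B$ is concentrated in non-positive degrees and is bimodule $3$-Calabi-Yau, and $J$ is finitely generated.
\smallskip

Let $M_n$ be the affine variety of semisimple $J$-modules of dimension $n$, and let $Z\subset M_n$ be an irreducible closed subvariety of dimension three. We write $E_v$ for the module given by a point $v$. We assume that there is a non-empty Zariski open subset $U\subset Z$ with the following properties for all $u\in U$.

\smallskip
(A2) $E_u$ is simple, and $\Ext^1(E_u,S)=0=\Ext^1(S,E_u)$ for every simple module $S\not\simeq E_u$ which is a summand of some $E_v$ with $v\in Z$.

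\smallskip
(A3) There are idempotents $e_1,\dots,e_m\in J$ such that the integers $\dim E_ue_i$ have greatest common divisor one.
\smallskip

Let $Y=\Spec R$ be the normalization of $Z$. We use the notation $E_v$ also for $v\in Y$. After shrinking $U$ we can assume that it is smooth, and we regard it as an open subset of $Y$.

In this section we prove the following.

\begin{thm}\label{Gorenstein}
The variety $Y$ has Gorenstein rational singularities, and it has projective crepant resolutions \'etale locally.
\end{thm}

\subsection{Local stability parameters}\label{local parameters}

The idempotents of $J$ give too few stability parameters for our purpose. We therefore use parameters attached to a point, in the spirit of the local quivers of \cite{LBP90}.

Let $c\in Y$ and write $E_c=\bigoplus_{j=1}^kS_j^{r_j}$ with pairwise non-isomorphic simple modules $S_j$. The function $\dim E_ve_i$ is constant on $Z$, so $\gcd(r_1,\dots,r_k)=1$ by (A3). By the density theorem we can choose $a\in J$ acting on each $S_j$ as $j$ times an idempotent of rank one.

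Let $\Aa_c$ be the Serre subcategory of $\fd J$ on which every eigenvalue of $a$ lies in one of the discs $|\lambda-j|<\frac12$, where $0\le j\le k$. For $F\in\Aa_c$, let $d_j(F)$ be the number of eigenvalues in the $j$-th disc, counted with multiplicity. This defines an additive dimension vector $d(F)$, and
\[\delta:=d(E_c)=\Big(n-\sum_jr_j,\ r_1,\dots,r_k\Big)\]
is indivisible. A \emph{parameter at $c$} is a function $\theta=\sum_j\theta_jd_j$ on $\Aa_c$ with rational coefficients and $\theta(E_c)=0$. Subject to this equation, the values $\theta(S_j)$ can be prescribed freely. Semistability in $\Aa_c$ is defined as in subsection~\ref{moduli}.

Let $Z_c\subset Z$ be the open set of points $v$ with $E_v\in\Aa_c$ and $d(E_v)=\delta$. Let $J'$ be obtained from $J$ by adjoining a complete set of orthogonal idempotents $\varepsilon_0,\dots,\varepsilon_k$ commuting with $a$. The spectral projections of $a$ make each object of $\Aa_c$ a $J'$-module, compatibly with morphisms and deformations.

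The map $M'_0\to M_n$ is \'etale on the locus where the spectra of $a$ on the different $\varepsilon_j$ are disjoint. Indeed, on this locus choosing the $\varepsilon_j$ amounts to factoring the characteristic polynomial of $a$ into coprime factors. The spectral projections select a sheet of this map over $Z_c$.

Let $\theta$ be generic. We restrict $M'_\theta$ to this sheet and take the reduced closure of the part lying over $U$. We obtain a space $X$ of pure dimension three, a projective morphism $X\to Z_c$ which is an isomorphism over $U$, and a family $\Ee$ on $X$. All of these are restrictions of algebraic objects defined over a scheme \'etale over $Z$. The fibres $E_x$ of $\Ee$ are pairwise non-isomorphic and $\theta$-stable, so
\begin{equation}\label{bricks}
\End(E_x)=\CC\quad\text{and}\quad\Hom(E_x,E_z)=0\ \text{ for }x\ne z.
\end{equation}
We denote by $\partial X$ the complement in $X$ of the preimage of $U$.

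\subsection{Proof of Theorem~\ref{Gorenstein}}

For $F\in\Dd^{\sf fd}(B)$ we define a perfect complex on $X$ by
\[\Psi F:=\RHom_B(F,\Ee)^\vee\simeq F\lten_B\Ee^\vee.\]
The minimal free complex representing $\Psi F$ at $z$ has rank $\dim\Ext^i(F,E_z)$ in degree $-i$. For a bounded complex $G$ of coherent sheaves with compact support, we put
\[\Phi G:=\RG(X,\Ee\ten G)\in\Dd^{\sf fd}(B).\]
Then $\Phi\Oo_x=E_x$ and $\Hom(F,\Phi G)\simeq\Hom_X(\Psi F,G)$.

\begin{prop}\label{BKR}
The space $X$ is smooth, $\omega_X\simeq\Oo_X$, and $\Psi\Phi\simeq{\rm id}$. In particular $\Phi$ is fully faithful.
\end{prop}

\begin{proof}
Consider the perfect complex $\mathcal Q=\RHom_B(p_1^*\Ee,p_2^*\Ee)^\vee$ on $X\times X$. By \eqref{bricks} and \eqref{CY}, outside the diagonal $\Delta$ it is locally a complex of two free modules. By (A2) and \eqref{CY}, its support outside $\Delta$ is contained in $\partial X\times\partial X$, which has dimension at most four. So the two free modules have the same rank, and the support is locally the zero set of one determinant. A non-empty zero set would have dimension at least five. Hence $\mathcal Q$ is supported on $\Delta$.

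It follows that $\Psi E_x$ is supported at $x$, where it is a free complex in degrees $-3,\dots,0$. The module $H^0(\Psi E_x)$ represents the functor $\Hom_J(E_x,\Ee\ten-)$ on $\Oo_{X,x}$-modules. By \eqref{bricks} it is cyclic, say $\Oo_{X,x}/I$. The universal map $E_x\to\Ee/I\Ee$ is an isomorphism on the closed fibre, so it trivializes the family over $\Oo_{X,x}/I$. Since $X$ is a subspace of a fine moduli space, $I$ is the maximal ideal. By Theorem~\ref{perfect}(a), $X$ is smooth at $x$ and $\Psi E_x\simeq\Oo_x$.

The evaluation map $\mathcal Q\to\Oo_\Delta$ is therefore an isomorphism on each $\{x\}\times X$, and so is an isomorphism. As $\mathcal Q$ is the kernel of $\Psi\Phi$, we get $\Psi\Phi\simeq{\rm id}$. Finally \eqref{CY families} gives $\Oo_\Delta^\vee\simeq\Oo_\Delta[-3]$, which means that $\omega_X$ is trivial.
\end{proof}

Since $X$ is smooth, its map to $Z_c$ factors through a resolution $\pi$ of the preimage $Y_c$ of $Z_c$ in $Y$. Grauert-Riemenschneider vanishing gives $\mathbf R\pi_*\Oo_X\simeq\mathbf R\pi_*\omega_X\simeq\Oo_{Y_c}$. By duality $Y_c$ is Gorenstein and $\pi$ is crepant. This proves Theorem~\ref{Gorenstein}.\qed

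\begin{dfn}
A \emph{model} $\pi:X\to V$ is the restriction of such a resolution, together with its family $\Ee$, to an open subset $V\subset Y_c$. For $v\in V$, we denote by $\Cc_v$ the category of bounded complexes on $X$ with coherent cohomology supported in $\pi^{-1}(v)$. An irreducible analytic subset of $X$ is \emph{horizontal} if its image is not a point.
\end{dfn}

\section{Supports of finite dimensional modules}

Let $\pi:X\to V$ be a model. Let $\theta$ be a parameter at some point of $Y$, not necessarily the point or the parameter used to construct $X$. We say that $X$ is \emph{$\theta$-semistable} if all the modules $E_x$ are. In this case a \emph{$\theta$-factor of $X$} is a $\theta$-factor of some $E_x$.

This section is devoted to the following criterion.

\begin{prop}\label{criterion}
Let $X$ be a $\theta$-semistable model. Assume that $\supp\Psi N$ contains no horizontal divisor for any $\theta$-factor $N$ of $X$. Then, for every $x\in X$, all $\theta$-factors of $E_x$ belong to $\Phi(\Cc_{\pi(x)})$.
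\end{prop}

\subsection{Multiplicities}

We call $F\in\fd J$ a \emph{boundary module} if each of its composition factors is a summand of some $E_v$ with $v\notin U$. By (A2) we then have $\supp\Psi F\subset\partial X$. For a prime divisor $H\subset\partial X$, let $m_H(F)$ be the alternating sum of the generic lengths along $H$ of the cohomology sheaves of $\Psi F$. The function $m_H$ is additive, and $m_H(E_x)=0$ for $x\in\partial X$ because $\Psi E_x=\Oo_x$.

\begin{lem}\label{amplitude}
Let $F$ be a boundary module and $z\in X$.
\begin{itemize}
\item[(a)] Assume that $\Hom(F,E_z)=0=\Hom(E_z,F)$. Then near $z$ the support of $\Psi F$ is empty or a divisor. For each prime divisor $H\subset\partial X$ through $z$ we have $m_H(F)\le0$, with equality only if $H\not\subset\supp\Psi F$.
\item[(b)] If exactly one of these two spaces is zero, then $z$ is a non-isolated point of $\supp\Psi F$.
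\item[(c)] The function $m_H$ is locally constant in families of boundary modules.
\end{itemize}
\end{lem}

\begin{proof}
(a) By \eqref{CY}, the minimal complex of $\Psi F$ at $z$ lies in degrees $-2$ and $-1$. It is generically acyclic. So it is $\mathcal G[1]$, where $\mathcal G$ is the cokernel of an injective square matrix.

(b) The minimal complex is non-zero and lies in three consecutive degrees. Over a regular local ring of dimension three, such a complex cannot have cohomology of finite length.

(c) Take a small disc meeting $\partial X$ in a single point, which is a smooth point of $\partial X$ lying on $H$, and meeting it transversally. The divisor of the determinant of $\Psi F$ near this point is $m_H(F)H$. So $m_H(F)$ is the Euler characteristic of the derived restriction of $\Psi F$ to the disc. In a family, these restrictions form a perfect complex whose support is finite over the base. Hence the Euler characteristic is locally constant.
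\end{proof}

The next lemma is the standard comparison of semistable limits, going back to \cite{Lan75}.

\begin{lem}\label{comparison}
Let $X\to V$ and $X'\to V'$ be $\theta$-semistable models, and let $x\in X$ lie over $v\in V\cap V'$. Then there is $x'\in X'$ over $v$ such that $E_x$ and $E_{x'}$ have the same $\theta$-factors.
\end{lem}

\begin{proof}
Choose a small disc in $X$ centred at $x$ whose other points lie over $U$. By properness it lifts to $X'$, with centre $x'$. The two families give $J$-stable $\CC[[t]]$-lattices $L$ and $L'$ in the same absolutely simple module over $\CC((t))$. We can assume $t^qL\subset L'\subset L$. The module $C=L/L'$ is the cokernel of $L'/t^qL'\to L/t^qL$, so it is $\theta$-semistable. The assertion now follows from the exact sequence
\[0\to\ker(t|_C)\to E_{x'}\to E_x\to C/tC\to0,\]
whose two outer terms have the same $\theta$-factors.
\end{proof}

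\subsection{Proof of Proposition~\ref{criterion}}

For a $\theta$-stable module $N$, the set of $z\in X$ such that $N$ is a $\theta$-factor of $E_z$ is a closed analytic subset. Indeed, it is the image of the closed subset of a flag bundle consisting of submodules $F'\subset F\subset E_z$ with
\[\theta(F')=\theta(F)=0,\quad\dim F/F'=\dim N,\quad\Hom(N,F/F')\ne0.\]

(i) We show that $\supp\Psi N$ lies over a discrete subset of $V$ for each $\theta$-factor $N$ of $X$.

If not, it has a horizontal component $\Gamma$. By hypothesis $\Gamma$ is a curve, and it lies in $\partial X$. Let $\mathcal N$ be the finite set of $\theta$-stable modules which are $\theta$-factors of $E_z$ for all $z\in\Gamma$. By Lemma~\ref{amplitude}(a), for general $z\in\Gamma$ there is a non-zero map $N\to E_z$ or $E_z\to N$. In particular $N\in\mathcal N$.

Choose such a point $z$ which lies on no component other than $\Gamma$ of the support of any $\Psi N'$ with $N'\in\mathcal N$. This is possible since, by hypothesis, none of these other components contains $\Gamma$. Only finitely many points of $Y$ arise from sums of modules in $\mathcal N$, so we can also assume that $E_z$ has a $\theta$-factor outside $\mathcal N$.

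Suppose that $\Hom(N,E_z)\neq0$; the other case is dual. Consider
\[0\to F\to E_z\to Q\to0,\]
where $F$ is the largest semistable submodule with all $\theta$-factors in $\mathcal N$. Then $0\ne F\ne E_z$, so $\Hom(E_z,F)=0$ by \eqref{bricks}. Near $z$ the support of $\Psi F$ is contained in $\Gamma$, and by Lemma~\ref{amplitude}(b) it contains a branch of $\Gamma$. The same holds for $\Psi Q$, since $\Psi E_z=\Oo_z$.

For $w\ne z$ on this branch we have $\Hom(Q,E_w)=0$ by \eqref{bricks}. Hence $\Hom(E_w,Q)\ne0$ by Lemma~\ref{amplitude}(a). So some $\theta$-stable submodule of $Q$ is a $\theta$-factor of $E_w$ for uncountably many $w\in\Gamma$, and therefore belongs to $\mathcal N$. This contradicts the maximality of $F$.

(ii) Let $v=\pi(x)$ and let $N$ be a $\theta$-factor of $E_x$. By (i), the part of $\Psi N$ supported over $v$ is a direct summand $G\in\Cc_v$. Adjunction gives a triangle
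\[N'\to N\to\Phi G\to N'[1]\]
with $\Ext^*(N',\Phi(\Cc_v))=0$. By \eqref{CY} also $\Ext^*(\Phi(\Cc_v),N')=0$, so the triangle splits. As $N$ is indecomposable, either it belongs to $\Phi(\Cc_v)$ or it is orthogonal to $\Phi(\Cc_v)$ on both sides.

There are no extensions between factors of these two kinds. So those of the second kind form a direct summand of $E_x$. This summand is orthogonal to $E_x=\Phi\Oo_x$, and is thus zero.\qed

\section{Main results}

\begin{thm}\label{main}
Assume (A1), (A2) and (A3). Let $y\in Y$, and let $\widehat R$ be the complete local ring of $Y$ at $y$.
\begin{itemize}
\item[(a)] $\Spec\widehat R$ has a projective crepant resolution with a tilting bundle $T$ of rank $n$, such that $T^\vee$ is a family of $J$-modules whose semisimplification is given by the map to $Z$.
\item[(b)] $\widehat R$ is Gorenstein, and $\End(T)$ is an NCCR of $\widehat R$.
\item[(c)] If $\widehat R$ is an isolated singularity, then $\CM(\widehat R)$ has a $2$-cluster tilting object, and $\underline{\CM}(\widehat R)$ is triangle equivalent to the generalized cluster category of a Jacobi-finite quiver with potential.
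\end{itemize}
\end{thm}

Parts (b) and (c) follow from (a) by Theorems~\ref{Gorenstein} and \ref{known}. Part (a) is clear for $y\in U$, so we assume $y\notin U$.

\subsection{Notation and plan of the proof}

Let $\Ss=\{S_1,\dots,S_k\}$ be the set of simple summands of $E_y$. We fix $\Aa_y$ and the dimension vector $d$ as in subsection~\ref{local parameters}.

By Theorem~\ref{Gorenstein}, $Y$ has canonical singularities. So there are only finitely many exceptional divisors of discrepancy zero over $Y$ \cite[Prop.~2.36]{KM98}. We replace $Y$ by a Zariski neighbourhood of $y$ such that no point other than $y$ is the centre of such a divisor, and such that all irreducible components of $Y\setminus U$ and of $\Sing Y$ contain $y$.

Let $\Sigma$ be the variety of triples $(F,F',v)$, where $v\in Y\setminus U$ and $F,F'$ are semisimple modules with $F\oplus F'\simeq E_v$. It is finite over $Y\setminus U$. Let $V\subset Y_y$ be the intersection of $Y$ with a small ball centred at $y$. We can assume that every connected component of the preimage of $V$ in $\Sigma$ contains a point over $y$, and that $V\setminus U$ and $\Sing V$ have finitely many irreducible components. Let
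\[C_1,\dots,C_r\]
be the two dimensional components of $V\setminus U$ together with the one dimensional components of $\Sing V$.

The proof has three steps. In subsection~\ref{step1} we choose auxiliary models $X_i$ near general points of the $C_i$, and use their multiplicities to define a parameter $\theta$ at $y$. In subsection~\ref{step2} we perturb $\theta$ to get a model $X$ over $V$, and show that Proposition~\ref{criterion} applies to it. In subsection~\ref{step3} we deduce that the dual of its family is tilting at $y$.

\subsection{The parameter $\theta$}\label{step1}

\begin{lem}\label{auxiliary}
For each $i$ there is a model $\pi_i:X_i\to V_i$, where $V_i\subset V\setminus\{y\}$ meets $C_i$, such that no module $E_x$ with $x\in X_i$ has a quotient in $\Ss$.
\end{lem}

\begin{proof}
Only finitely many points of $Y$ are sums of modules in $\Ss$. Choose $c\in C_i$ such that $E_c$ has a simple summand outside $\Ss$. Then there is a generic parameter at $c$ which is positive on all summands of $E_c$ belonging to $\Ss$. None of these is a quotient of a semistable module. The other members of $\Ss$ are not summands of $E_v$ for $v$ near $c$. So the corresponding model has the required property over a small neighbourhood $V_i$ of $c$.
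\end{proof}

We take $V_i$ to be a small ball in $Y$, so that $\partial X_i$ has finitely many components. We write $\Phi_i$ and $\Psi_i$ for the functors attached to $X_i$. For a boundary module $F$ we put
\[m(F):=\sum_{i=1}^r\ \sum_{H\subset\partial X_i}m_H(F),\]
where $H$ runs through prime divisors, and we define
\[\theta:=\sum_{j=1}^km(S_j)\,d_j .\]

\begin{lem}\label{linear}
The function $\theta$ is a parameter at $y$, and $\theta(F)=m(F)$ for each summand $F$ of $E_v$ with $v\in V\setminus U$.
\end{lem}

\begin{proof}
The functions $m_H(F)$ are locally constant on $\Sigma$. To see this, apply Lemma~\ref{amplitude}(c) to the space of matrix representations lying over $\Sigma$; its connected components are closed and invariant, so they have disjoint closed images in the quotient $\Sigma$. The function $d(F)$ is locally constant on the part of $\Sigma$ over $V$.

By the choice of $V$, there is thus a summand $F_0$ of $E_y$ with $d(F)=d(F_0)$ and $m_H(F)=m_H(F_0)$ for all $H$. Since $\theta(S_j)=m(S_j)$, we get $\theta(F)=m(F)$. For $H\subset\partial X_i$ and $x\in H$, the case $F=E_{\pi_i(x)}$ gives $m_H(E_y)=m_H(E_x)=0$. Hence $\theta(E_y)=0$.
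\end{proof}

The next result is the key step.

\begin{prop}\label{key}
Each $X_i$ is $\theta$-semistable, and for $x\in X_i$ all $\theta$-factors of $E_x$ belong to $\Phi_i(\Cc_{\pi_i(x)})$.
\end{prop}

\begin{proof}
Over $U$ the modules $E_x$ are simple, and there is nothing to check. Let $x\in\partial X_i$, let $Q$ be a quotient of $E_x$, and let $H$ be a prime divisor in $\partial X_j$ for some $j$.

The Zariski closure of $\pi_j(H)$ is a component of $Y\setminus U$ or of $\Sing Y$, so it contains $y$. For a simple module $S\notin\Ss$, the set of $v$ such that $S$ is a summand of $E_v$ is Zariski closed and does not contain $y$. Hence we can choose $z\in H$ such that all common composition factors of $Q$ and $E_z$ lie in $\Ss$.

Suppose that there is a non-zero map $Q\to E_z$ or $E_z\to Q$. A simple quotient of its image lies in $\Ss$, and it is a quotient of $E_x$ or of $E_z$. This contradicts Lemma~\ref{auxiliary}. By Lemma~\ref{amplitude}(a) we conclude that
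\begin{equation}\label{sign}
m_H(Q)\le0,\quad\text{with equality only if }H\not\subset\supp\Psi_jQ.
\end{equation}
Summing over all $H$ and using Lemma~\ref{linear}, we get $\theta(Q)\le0$. Thus $E_x$ is $\theta$-semistable.

If $\theta(Q)=0$, then by \eqref{sign} the support of $\Psi_iQ$ contains no divisor. Each $\theta$-factor of $E_x$ is the kernel of a surjection between two such quotients, so it has the same property. Now apply Proposition~\ref{criterion}.
\end{proof}

\subsection{The model over $V$}\label{step2}

Choose a generic parameter at $y$ so close to $\theta$ that its stable modules of dimension vector $d(E_y)$ are $\theta$-semistable. Let $\pi:X\to V$ be the corresponding model, with family $\Ee$ and functors $\Phi$ and $\Psi$.

\begin{prop}\label{compact factors}
For each $x\in X$, all $\theta$-factors of $E_x$ belong to $\Phi(\Cc_{\pi(x)})$.
\end{prop}

\begin{proof}
Let $x\in\partial X$, let $N$ be a $\theta$-factor of $E_x$, and let $H\subset\partial X$ be a horizontal prime divisor. As $\pi$ is crepant, $\pi(H)=C_i$ for some $i$. Choose $z,z'\in H$ lying over distinct points $v,v'$ of $C_i\cap V_i$.

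By Lemma~\ref{comparison} and Proposition~\ref{key}, the $\theta$-factors of $E_z$ lie in $\Phi_i(\Cc_v)$ and those of $E_{z'}$ lie in $\Phi_i(\Cc_{v'})$. These two categories are orthogonal. So we can assume that $N$ is not a $\theta$-factor of $E_z$. Then $\Hom(N,E_z)=0=\Hom(E_z,N)$, and Lemma~\ref{amplitude}(a) gives $m_H(N)\le0$, with equality only if $H\not\subset\supp\Psi N$.

The sum of the numbers $m_H(N)$ over all $\theta$-factors of $E_x$ is $m_H(E_x)=0$. So equality holds for each of them, and Proposition~\ref{criterion} applies.
\end{proof}

\begin{lem}\label{constant}
The modules $E_x$ with $x\in\pi^{-1}(y)$ all have the same $\theta$-factors.
\end{lem}

\begin{proof}
Let $\Gamma\subset\pi^{-1}(y)$ be an integral curve. A power of the annihilator of $E_y$ kills $\Ee|_\Gamma$. So the cohomology of $\Phi\Oo_\Gamma$ has composition factors in $\Ss$, and $\theta(\Phi\Oo_\Gamma)=m(\Phi\Oo_\Gamma)$, where both functions are extended additively to complexes.

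Let $z\in X_i$. By Lemma~\ref{comparison} and Proposition~\ref{compact factors}, we have $E_z\in\Phi(\Cc_v)$ with $v=\pi_i(z)\ne y$. Hence $\Ext^*(\Phi\Oo_\Gamma,E_z)=0$. This shows that $\Psi_i\Phi\Oo_\Gamma=0$ for all $i$. By Riemann-Roch we obtain
\[\sum_j\theta_j\deg(\Ee\varepsilon_j|_\Gamma)=\theta(\Phi\Oo_\Gamma)=m(\Phi\Oo_\Gamma)=0.\]
Therefore $X\to M'_\theta$ contracts $\Gamma$. The fibre $\pi^{-1}(y)$ is projective and connected, so it is mapped to a single point.
\end{proof}

Let $N_1,\dots,N_\ell$ be these $\theta$-factors. By Proposition~\ref{compact factors} we can write $N_i=\Phi G_i$ with $G_i\in\Cc_y$. Let $\Tt\subset\Dd^{\sf fd}(B)$ consist of the objects whose cohomology modules are filtered by the $N_i$. It is a thick subcategory, since the $N_i$ are simple objects of the category of $\theta$-semistable modules.

\begin{lem}\label{image}
We have $\Phi(\Cc_y)\subset\Tt$.
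\end{lem}

\begin{proof}
Let $P$ be the reduced projective scheme parametrizing a point $x\in\pi^{-1}(y)$ together with a filtration of $E_x$ with $\theta$-stable quotients. By Lemma~\ref{constant} it is the disjoint union of closed pieces on which the order of the factors is fixed. The map $p:P\to X$ has image $\pi^{-1}(y)$.

On each piece, $p^*\Ee$ is filtered by families $\mathcal F$ all of whose fibres are isomorphic to a single $N_i$. As $P$ is reduced and $\End(N_i)=\CC$, the sheaf $\mathcal L=\Hom_J(N_i,\mathcal F)$ is a line bundle, and $\mathcal F\simeq N_i\ten\mathcal L$. The projection formula then gives $\Phi(\mathbf Rp_*\Oo_P\lten K)\in\Tt$ for every perfect complex $K$ on an algebraic scheme defining $X$.

The objects $G\in\Cc_y$ such that $\Phi(G\lten K)\in\Tt$ for all $K$ form a thick tensor ideal. It contains $\mathbf Rp_*\Oo_P$, whose support is $\pi^{-1}(y)$. By Theorem~\ref{perfect}(b) it is all of $\Cc_y$.
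\end{proof}

\subsection{$T$ is a tilting bundle}\label{step3}

Let $\widehat X\to\Spec\widehat R$ be the projective crepant resolution obtained from $X$ by base change, and let $T$ be the pull-back of $\Ee^\vee$. We identify $\Cc_y$ with the category of complexes on $\widehat X$ supported on the closed fibre. As a complex of vector spaces, $\Phi G$ is then $\RHom(T,G)$. Let $K$ be the Koszul complex on a set of generators of the maximal ideal of $\widehat R$, placed in non-positive degrees.

\begin{proof}[Proof of Theorem~\ref{main}(a)]
(i) We show that $\Ext^{>0}_{\widehat X}(T,T)=0$.

Put $G=T\ten_{\widehat R}K\in\Cc_y$. Since $\RHom(T,G_i)=N_i$ is concentrated in degree zero, the complex
\[\RHom_B(\Phi G,N_i)\simeq\RHom(G,G_i)\simeq K^\vee\ten_{\widehat R}\RHom(T,G_i)\]
has no cohomology in negative degrees. Let $q$ be maximal with $H^q(\Phi G)\ne0$. By Lemma~\ref{image} this module maps onto some $N_i$, which gives a non-zero morphism $\Phi G\to N_i[-q]$. Hence $q\le0$.

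On the other hand $\Phi G\simeq\RHom(T,T)\ten_{\widehat R}K$. By Nakayama's lemma, tensoring with $K$ does not change the top degree of cohomology. This proves the claim.

(ii) We show that $T$ generates.

Let $G\in\Dd^-({\sf coh}\,\widehat X)$ satisfy $\RHom(T,G)=0$, and put $G'=G\ten_{\widehat R}K$. For each $q$ we have $\tau_{\ge-q}G'\in\Cc_y$. As $\RHom(T,G')=0$ and the fibres have dimension at most two, $\Phi(\tau_{\ge-q}G')$ lies in degrees at most $-q$. The functor $\Psi$ is right $t$-exact and $\Psi\Phi\simeq{\rm id}$, so $\tau_{\ge-q}G'$ also lies in degrees at most $-q$. Letting $q$ grow, we get $G'=0$. Then $G=0$ by Nakayama's lemma and properness.

Now let $F$ be a coherent sheaf on $\widehat X$. By (i), the cone of
\[\RHom(T,F)\lten_{\End(T)}T\to F\]
is right orthogonal to $T$, so it vanishes. Thus $F$ is isomorphic to a right bounded complex of finite sums of summands of $T$. Since $\widehat X$ is regular, $F$ is a direct summand of a sufficiently long brutal truncation of this complex. Hence $T$ generates $\Dd^{\rm b}({\sf coh}\,\widehat X)$ as a thick subcategory.
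\end{proof}

\section{Applications}

\subsection{Generically commutative Calabi-Yau algebras}

In the following situation the hypotheses can be checked after a localization.

\begin{cor}\label{normal element}
Let $B$ satisfy (A1), and let $t\in J$ satisfy $tJ=Jt$. Assume that $J[t^{-1}]\simeq{\sf M}_n(A)$ for a commutative domain $A$ of dimension three, and that $J$ has idempotents whose ranks in ${\sf M}_n(A)$ have greatest common divisor one. Let $R$ be the normalization of the subalgebra of $A$ generated by the traces of the elements of $J$. Then $R$ is Gorenstein with rational singularities, and all its complete local rings at maximal ideals have NCCRs.
\end{cor}

\begin{proof}
The locus in $M_n$ where $t$ acts invertibly is $U=\Spec A$, and it consists of simple modules. Let $Z$ be its closure. Since functions on $M_n$ are generated by traces \cite{LBP90}, the normalization of $Z$ is $\Spec R$.

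Distinct points of $U$ have no extensions, as an extension would be a module over ${\sf M}_n(A)$. Since $tJ=Jt$, the kernel and the image of a power of $t$ on any module are submodules. So $t$ kills every other simple module occurring in $Z$, and Fitting's lemma splits its extensions with the $E_u$. Thus (A2) holds, and (A3) is assumed. Apply Theorems~\ref{Gorenstein} and \ref{main}.
\end{proof}

\subsection{Singularities with a cluster tilting module}

\begin{cor}\label{characterization}
Let $C$ be a complete local normal $\CC$-algebra of dimension three with residue field $\CC$ and an isolated singularity. The following are equivalent.
\begin{itemize}
\item[(a)] $C$ is Gorenstein and $\CM(C)$ has a $2$-cluster tilting object.
\item[(b)] $C$ is a complete local ring of the normalization of $Z$, for some $B$ and $Z$ satisfying (A1), (A2) and (A3).
\end{itemize}
\end{cor}

\begin{proof}
Theorem~\ref{main} shows that (b) implies (a). Assume (a), and let $M$ be a cluster tilting module. The ring $C$ is algebraizable \cite{Art69}. The module $M$ is locally free on the punctured spectrum, so it is defined on an \'etale neighbourhood of the singular point \cite{Elk73}. After shrinking, we obtain a finitely generated normal Gorenstein domain $R$ with completion $C$, with $\omega_R\simeq R$, and with an NCCR $B=\End_R(R\oplus M')$.

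The algebra $B$ is bimodule $3$-Calabi-Yau \cite[Thm 7.2.14]{Gin06}. Over the smooth locus $U$ of $\Spec R$ it is Morita equivalent to its centre, and its trace ring is $R$. So the closure $Z$ of $U$ in the space of semisimple modules is $\Spec R$. Modules with different central characters have no extensions, which gives (A2). The idempotent of the summand $R$ gives (A3).
\end{proof}

Together with \cite{Dao10}, this shows that the singularity $x_0^4+x_1^3+x_2^3+x_3^3=0$ does not arise as in (b) from any quiver with potential, although it has a crepant resolution.

\subsection{Quotient singularities}

Allowing DG algebras has the advantage that (A1) is preserved by derived universal localization. We use this for non-generic stability parameters on McKay quivers.

\begin{cor}
Let $G\subset{\sf SL}_3(\CC)$ be any finite subgroup, and let $\eta$ be any rational stability parameter for $G$-constellations. Let $Y_\eta$ be the normalization of the component of the moduli space of $\eta$-semistable $G$-constellations which contains the free orbits. Then every complete local ring of $Y_\eta$ has an NCCR. At each isolated singular point, the stable category of Cohen-Macaulay modules is a generalized cluster category.
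\end{cor}

\begin{proof}
Let $\Lambda=\CC[x_1,x_2,x_3]*G$, which is bimodule $3$-Calabi-Yau. Semi-invariants are spanned by determinants \cite{DZ01}. So the moduli space is covered by affine open sets, each parametrizing semisimple modules over the universal localization $\Lambda_\sigma$ at a map $\sigma$ between finitely generated projective modules.

The derived localization $B$ at $\sigma$ is non-positive with $H^0(B)=\Lambda_\sigma$ \cite{Dwy06}, and it is bimodule $3$-Calabi-Yau \cite[Prop.~3.10]{Kel11}. Let $U$ be the set of free orbits in the open set considered. The centre of $\Lambda$ remains central in $\Lambda_\sigma$, and it separates each point of $U$ from all other simple modules. This gives (A2). The idempotent of the trivial representation gives (A3). Now apply Theorem~\ref{main}.
\end{proof}

\section{Examples coming from dimer models}

Consider a dimer model on a torus which has a perfect matching. We impose no consistency condition. Let $(Q,W)$ be the dual quiver with potential, with $n$ vertices, and let $B$ be its Ginzburg algebra.

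In the Jacobian algebra $J$, all boundaries of faces of $Q$ starting at a given vertex are equal. Summing one of them for each vertex gives a central element $t$. Inverting $t$ inverts all the arrows, so $J[t^{-1}]$ is the algebra of a connected groupoid. Its vertex group is a central extension of the fundamental group $\ZZ^2$ of the torus by the cyclic group generated by $t$. A perfect matching defines a homomorphism from this group to $\ZZ$ sending $t$ to $1$. Hence the group is $\ZZ^3$, and
\[J[t^{-1}]\simeq{\sf M}_n(\CC[\ZZ^3]).\]
The vertex idempotents have rank one, so Corollary~\ref{normal element} applies.

Here $R$ is the normalization of the toric ring generated by the classes of the oriented cycles of $Q$. If every edge lies in a perfect matching, it is the toric singularity of the characteristic polygon \cite{IU08}. The vertex idempotents split the bundle $T$ of Theorem~\ref{main} into $n$ line bundles, possibly with repetitions. So we obtain an NCCR given by modules of rank one, indexed by the faces of the original dimer model.

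The existence of such NCCRs for toric threefolds is due to Broomhead \cite{Bro12}, and it was extended to certain finite quotients in \cite{INU19}. Those proofs pass through consistent dimer models, as does the application in \cite[Section 6]{AIR15}. The argument above works directly with the given model, and Theorem~\ref{main} makes no use of the torus action.

\end{document}
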